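\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rq}{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\en}[1]{\mu_{\langle #1\rangle}}
\newcommand{\lip}{\operatorname{lip}}

\title{One-dimensional decomposition of Dirichlet forms\\ and the closability problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every regular Dirichlet form is an integral of one-dimensional Dirichlet integrals along paths, and that a single measure on paths gives both the form and its domain. This yields a necessary and sufficient condition for closability on $\R^d$, which for $d=1$ is Hamza's theorem. We also show that every symmetric diffusion without killing is a time change of the diffusion of a metric measure space, and we obtain a converse to the lent particle formula on the Poisson space.
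\end{abstract}

\noindent{\bf AMS 2020 subject classifications:} Primary 31C25, 60J46; secondary 60G57, 60H07, 46E36\\
{\bf Keywords:} Dirichlet forms, closability, Hamza's condition, superposition principle, Poisson functionals

\section{Introduction}

Our purpose is to describe all Dirichlet forms in terms of the simplest one, $D(f)=\int_0^1f'(s)^2ds$. We show (Theorem \ref{main}) that for every regular strongly local Dirichlet form $(\cE,\cF)$ there is a measure $\Pi$ on continuous paths $w$ such that
\begin{equation}\label{intro}
\cE(u)=\int D(u\circ w)\,\Pi(dw),
\end{equation}
and such that $\cF$ consists exactly of the square integrable functions having a version for which the right-hand side is finite. The state space needs no linear or differentiable structure and no distinguished metric, and the form need not have a carr\'e du champ. Forms with jumps and killing have the same description when the paths are allowed to cross each jump along a segment (Theorem \ref{jumps}). If the paths are regarded as electric wires, every symmetric Markov process is thus given by a network and a speed measure, just as a linear diffusion is given by a scale and a speed measure.

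The question goes back to the closability problem. Hamza \cite{hamza} proved that $\int u'^2d\nu$ is closable on the line if and only if $\nu=a\,dx$, where $a$ vanishes a.e. outside the largest open set on which $1/a$ is locally integrable (see Fukushima-Oshima-Takeda \cite{fot} \S3.1). In higher dimension, the usual way to obtain closed forms is to add up such forms along parallel lines (Albeverio-R\"ockner \cite{ar}). It is in this setting that Song \cite{song} and Bouleau-Denis \cite{bd} established the energy image density property, which the latter authors then carried to the Poisson space, where they compute by moving one particle at a time. That this property survives without any lines was the conjecture of Bouleau and Hirsch, now a theorem of Eriksson-Bique and Murugan \cite{em}. It remained to know what a general closed form looks like. Straight lines do not suffice: Pugachev \cite{pugachev} found a closable gradient form on the plane whose partial forms are not closable.

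Formula (\ref{intro}) says that it is enough to bend the lines. In particular (Theorem \ref{clos}), a form $\sum_{ij}\int\partial_iu\,\partial_ju\,d\nu_{ij}$ is closable, with respect to a measure which dominates the $\nu_{ij}$, if and only if
$$\nu_{ij}(B)=\int\!\!\int_0^1\1_B(w_s)\,\dot w^i_s\,\dot w^j_s\,ds\,\Pi(dw)$$
for some measure $\Pi$ on curves of finite energy. To our knowledge no such description of all the closable forms was available for $d\geq2$.

Energies have been related to curves in several ways. One line of work gives necessary conditions for closability, based on the theorem of De Philippis-Rindler \cite{dr} and on decomposability bundles (Di Marino-Lu\v{c}i\'c-Pasqualetto \cite{dlp}, Alberti-Bate-Marchese \cite{abm}).

Another one starts from a metric and defines the length of the gradient as the least function that controls the derivatives along almost all curves (Cheeger \cite{cheeger}, Ambrosio-Gigli-Savar\'e \cite{ags1}). The result closest to Theorem \ref{clos} belongs here. The closable part of $\int|\nabla u|^2dm$ on $\R^d$ is described by a bundle of tangent spaces (Bouchitt\'e-Buttazzo-Seppecher \cite{bbs}), and Lu\v{c}i\'c-Pasqualetto-Rajala \cite{lpr} proved that this bundle is spanned by the velocities of test plans. In these works the curves detect the gradient, through a supremum over all admissible families, whereas in (\ref{intro}) one family adds up exactly to the form. Moreover a Dirichlet form is in general not the Cheeger energy of its intrinsic metric (Sturm \cite{sturm}). We shall see in Theorem \ref{metric} that this obstruction disappears after a change of time.

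Our starting point is a third one, the decomposition of a vector field into flow lines, due to Smirnov \cite{smirnov}. We use it in the form of the superposition principle of Ambrosio-Trevisan \cite{at}, who apply it to derivations through a countable system of coordinates. That gradients of functions in the domain of the generator give normal currents in such coordinates is also the basis of one of the proofs in \cite{em}. This provides a set of wires for each vector field having a divergence. The two new steps are to split the whole carr\'e du champ into such pieces of rank one with no remainder, and to add a few very thin wires which force the right domain.

\medskip
{\it\noindent Contents

1. Introduction

2. Networks and flows

3. The structure theorem

4. Closability and change of time

5. The domain of the lent particle formula

6. Examples.}

\section{Networks and flows}

In this part we define the form of a network, and we attach a network to each vector field having an integrable divergence.

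Let $X$ be a locally compact separable metrizable space and $m$ a Radon measure with full support. We write $X_\partial=X\cup\{\partial\}$ for the one-point compactification, $\partial$ being isolated if $X$ is compact. {\it Functions on $X$ are extended by $u(\partial)=0$.} The Dirac mass at $x$ is $\varepsilon_x$.

We follow the terminology of \cite{fot}. For a regular Dirichlet form $(\cE,\cF)$ on $L^2(m)$ we put $\cC=\cF\cap C_c(X)$ and $\cE=+\infty$ outside $\cF$. Sets of capacity zero are called polar. Elements of $\cF$ are always represented by versions which are quasi-continuous on $X_\partial$ (\cite{fot} Theorem 2.1.3). A sequence converging in $\cF$ has a subsequence converging outside a polar set. If the form is strongly local, the energy measure $\en u$ is normalized by $\en u(X)=\cE(u)$. It charges no polar set and obeys the chain rule (\cite{fot} \S3.2). The form has a carr\'e du champ when $\en u\ll m$ for all $u$.

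\subsection{The form of a network}

For a real Borel function $f$ on $[0,1]$ we set $D(f)=\int_0^1f'^2ds$ if $f$ is a.e. equal to a function in $H^1(0,1)$, whose derivative is then denoted by $f'$, and $D(f)=+\infty$ otherwise.

\begin{Def}
A wire is an element of $W=C([0,1],X_\partial)$. A network is a $\sigma$-finite Borel measure $\Pi$ on $W$. Its energy and its occupation measure are
$$E_\Pi(u)=\int D(u\circ w)\,\Pi(dw),\qquad \sigma_\Pi(B)=\int\!\!\int_0^1\1_B(w_s)\,ds\,\Pi(dw),$$
for Borel $u:X\to\R$ and $B\subset X$. If $E_\Pi(u)<\infty$ we put
$$\Gamma_\Pi[u](B)=\int\!\!\int_0^1\1_B(w_s)\,(u\circ w)'(s)^2\,ds\,\Pi(dw).$$
\end{Def}

Since $(u\circ w)'=0$ a.e. on $\{w=\partial\}$, the total mass of $\Gamma_\Pi[u]$ is $E_\Pi(u)$. The following is the easy half of the correspondence between networks and forms.

\begin{Pro}\label{easy}
a) If $u_n\to u$ $\sigma_\Pi$-a.e., then $E_\Pi(u)\leq\liminf E_\Pi(u_n)$.

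b) If $\sigma_\Pi\ll m$, then $E_\Pi$ is a closed form on $L^2(m)$. If its domain is dense, it is a local Dirichlet form with carr\'e du champ $d\Gamma_\Pi[u]/dm$.
\end{Pro}

\begin{proof}
Suppose that $f_n\to f$ a.e. and that $D(f_n)$ is bounded. The continuous versions of the $f_n$ are equicontinuous and converge on a dense set. Hence they converge uniformly, and their derivatives converge weakly in $L^2$. So $D$ is lower semicontinuous for convergence in measure. This shows that $w\mapsto D(u\circ w)$ is measurable, and gives a) by the theorems of Fubini and Fatou.

If $\sigma_\Pi\ll m$, then $E_\Pi$ is well defined and lower semicontinuous on $L^2(m)$, that is, closed. The contraction property and the chain rule hold on each wire.
\end{proof}

\subsection{Flows}

Until the end of \S3.2 we assume:

\medskip
\noindent\underline{Hypothesis (L)}: $(\cE,\cF)$ is a regular strongly local Dirichlet form on $L^2(m)$.
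\medskip

Fix $\phi_1,\phi_2,\ldots$ in $\cC$ whose linear span is dense in $\cF$ and in $C_0(X)$, with $\sum_n\cE(\phi_n)<\infty$, and put
$$\mu=m+\sum_n\en{\phi_n}.$$
The measure $\mu$ charges no polar set and $\mu-m$ is finite. By density, a Borel set is $\mu$-negligible if and only if it is negligible for $m$ and for all the energy measures. In particular $\mu$ is equivalent to $m$ when there is a carr\'e du champ.

The form $\cE$ with domain $\cF^\mu=\cF\cap L^2(\mu)$ is a Dirichlet form on $L^2(\mu)$. Indeed $\cF^\mu$ contains $\cC$, and a Cauchy sequence in $\cF^\mu$ converges in $\cF$, hence $\mu$-a.e. along a subsequence. Let $L$ be its generator and $G=(1-L)^{-1}$.

Let $\cH=L^2(\mu;\ell^2)$, with norm $\|\cdot\|$. Applying the Gram-Schmidt procedure at each point to the matrix $(d\en{\phi_i,\phi_j}/d\mu)$, and extending by continuity, we get the usual gradient (cf. \cite{bh} Chap. V). It is a linear map $\nabla:\cF\to\cH$ with $\en u=|\nabla u|^2\mu$, and it satisfies the chain rule.

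We call $v\in\cH$ a {\it flow} if there is $f\in L^1(\mu)$ such that
\begin{equation}\label{flow}
\int\nabla u\cdot v\,d\mu=\int uf\,d\mu\qquad\forall u\in\cC.
\end{equation}
The function $f$ is then unique and is denoted by $\nabla^*v$.

\begin{Le}\label{dense}
a) If $h\in L^1\cap L^2(\mu)$, then $\nabla Gh$ is a flow and $\nabla^*\nabla Gh=h-Gh$.

b) If $v$ is a flow and $\varphi\in\cC$, then $\varphi v$ is a flow and $\nabla^*(\varphi v)=\varphi\nabla^*v-\nabla\varphi\cdot v$.

c) The flows form a dense subspace of $\cH$.
\end{Le}

\begin{proof}
Point a) holds because $G$ contracts the $L^1$ norm. For b), apply (\ref{flow}) to $u\varphi$.

Let $\xi$ be orthogonal to all flows. The functions $Gh$ of a) are dense in $\cF^\mu$, so $\int\nabla u\cdot\xi\,d\mu=0$ for all $u\in\cC$. Thus $\xi$ is itself a flow, and $\xi=0$.
\end{proof}

\subsection{The wires of a flow}

We use the following superposition principle (Ambrosio-Trevisan \cite{at} Theorem 7.1).

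\medskip
{\it Let $c=(c^i)$ be a Borel vector field on $\R^\N$ and $(\nu_t)_{t\in[0,1]}$ a weakly continuous family of finite positive measures of constant mass. Assume that $\int_0^1\!\int|c^i|\,d\nu_t\,dt<\infty$ for each $i$, and that
$$\frac d{dt}\int F\,d\nu_t=\int\sum_ic^i\partial_iF\,d\nu_t$$
for every $C^1_b$ function $F$ of finitely many coordinates. Then there is a measure on $C([0,1],\R^\N)$ with marginals $\nu_t$, carried by paths $y$ whose coordinates are absolutely continuous and satisfy $\dot y^i_t=c^i(y_t)$ for a.e. $t$.}
\medskip

In the next statement $r$ plays the role of a resistance. By convention $0/0=0$.

\begin{Pro}\label{wires}
Let $v$ be a flow and let $r\in L^1(\mu)$ satisfy $r\geq|v|^2$. There is a finite network $\Lambda=\Lambda(v,r)$, with $\sigma_\Lambda\ll\mu$, such that:

a) each polar set is avoided by almost every wire, each $u\in\cF$ is absolutely continuous along almost every wire, and
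$$\Gamma_\Lambda[u]=\frac{(\nabla u\cdot v)^2}{r}\,\mu\,;$$

b) if $u$ is bounded and Borel with $E_\Lambda(u)<\infty$, and if $\varphi\in\cC$ or $\varphi=1$, then
$$\Big|\int u\,\nabla^*(\varphi v)\,d\mu\Big|\leq E_\Lambda(u)^{1/2}\Big(\int\varphi^2r\,d\mu\Big)^{1/2}.$$
\end{Pro}

\begin{proof}
$1^o$. {\it Construction.} We identify $X_\partial$ with a compact subset of $\R^\N$ through the map $(\phi_n)$, so that $\partial$ is the origin. Put
$$f=\nabla^*v,\qquad\rho=f\mu-\Big(\int f\,d\mu\Big)\varepsilon_\partial,\qquad b^n=\frac{\nabla\phi_n\cdot v}r.$$
The positive and negative parts $\rho^\pm$ of $\rho$ have the same mass, and $b^n\in L^1(r\mu)$. If $F$ is a $C^1$ function of finitely many coordinates, then $F-F(\partial)\in\cC$, and (\ref{flow}) reads
\begin{equation}\label{div}
\int\sum_nb^n\partial_nF\;r\,d\mu=\int F\,d\rho.
\end{equation}

As in \cite{smirnov}, we absorb the sources by means of one more coordinate $z\in\R$. Let $c$ be the vector field equal to $(b,0)$ on $X\times\{0\}$, to $(0,1)$ on $\{z\neq0\}$, and to zero elsewhere. Let
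$$\nu_t=r\mu\otimes\varepsilon_0+\rho^-\otimes\1_{(t-1,0)}(z)dz+\rho^+\otimes\1_{(0,t)}(z)dz.$$
For a test function $F(x,z)$, formula (\ref{div}) gives
\begin{align*}
\int\sum_ic^i\partial_iF\,d\nu_t&=\int F(\cdot,0)\,d\rho+\int\big(F(\cdot,0)-F(\cdot,t-1)\big)d\rho^-\\
&\qquad+\int\big(F(\cdot,t)-F(\cdot,0)\big)d\rho^+\\
&=\int F(\cdot,t)\,d\rho^+-\int F(\cdot,t-1)\,d\rho^-=\frac d{dt}\int F\,d\nu_t.
\end{align*}
The superposition principle provides a finite measure $\Lambda$ on paths $(w,z)$. Almost every $w$ lies in the compact set $X_\partial$ at rational times, hence at all times. Our network is the law of $w$, still denoted by $\Lambda$. It has the following properties:
\begin{itemize}
\item the law of $w_t$ is $r\mu+(1-t)\rho^-+t\rho^+$, so that $\sigma_\Lambda=(r+|f|/2)\mu$;
\item the law of $w_t$ restricted to the event $\{z_t=0\}$ is $r\mu$;
\item $w$ is locally constant on the open set $\{t:z_t\neq0\}$;
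\item for $u$ in the linear span of the $\phi_n$,
\end{itemize}
\begin{equation}\label{der}
(u\circ w)'(t)=\1_{\{z_t=0\}}\,\frac{\nabla u\cdot v}r(w_t)\qquad\Lambda\otimes dt\mbox{-a.e.}
\end{equation}

$2^o$. {\it Proof of a).} For any $u\in\cF$, the square of the right-hand side of (\ref{der}) has integral $\int(\nabla u\cdot v)^2r^{-1}d\mu\leq\cE(u)$. Take $u_k$ in the span of the $\phi_n$ converging to $u$ in $\cF$ and $\mu$-a.e. Along a subsequence, for almost every $w$, we have $u_k\circ w\to u\circ w$ a.e. and the derivatives converge in $L^2(0,1)$. So (\ref{der}) holds for all $u\in\cF$, and this gives the formula for $\Gamma_\Lambda[u]$.

We claim that if $O_k$ are open sets whose capacities tend to zero, then $\Lambda(w\mbox{ meets }O_k)\to0$. Choose compact sets $K_k\subset O_k$ with
$$\Lambda(w\mbox{ meets }K_k)\geq\Lambda(w\mbox{ meets }O_k)-1/k.$$
There are $u_k\in\cC$ with $0\leq u_k\leq1$, $u_k=1$ on $K_k$ and $u_k\to0$ in $\cF$ (\cite{fot} Lemma 2.2.7). As $u_k\circ w$ is continuous, its maximum is at most $\int_0^1u_k(w_t)dt+D(u_k\circ w)^{1/2}$. Hence
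$$\Lambda(w\mbox{ meets }K_k)\leq\int u_k\,d\sigma_\Lambda+\Lambda(W)^{1/2}\cE(u_k)^{1/2}.$$
This tends to zero, because $\sigma_\Lambda$ is finite and charges no polar set. The claim follows.

Consequently almost every wire avoids a given polar set. Likewise a given quasi-continuous function is continuous along almost every wire. Therefore, for $u\in\cF$, the function $u\circ w$ coincides everywhere with its $H^1$ version.

$3^o$. {\it Proof of b).} Let $U$ be bounded and Borel with $E_\Lambda(U)<\infty$. Then $(U\circ w)'$ is $\Lambda\otimes dt$-integrable. The function $t\mapsto\int U(w_t)\,d\Lambda$ is affine, with slope $\int U\,d\rho=\int Uf\,d\mu$. By Fubini's theorem, its derivative in the sense of distributions is $\int(U\circ w)'(t)\,d\Lambda$. Hence
$$\int Uf\,d\mu=\int\!\!\int_0^1(U\circ w)'\,dt\,d\Lambda.$$
Take $U=u\varphi$ and, if $\varphi\in\cC$, use (\ref{der}) for $\varphi$. Since $(u\circ w)'=0$ a.e. on $\{z\neq0\}$, we obtain in both cases
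$$\int u\,\nabla^*(\varphi v)\,d\mu=\int\!\!\int_0^1\1_{\{z_t=0\}}\,\varphi(w_t)\,(u\circ w)'(t)\,dt\,d\Lambda.$$
The Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\section{The structure theorem}

\subsection{Splitting into flows}

The network $\Lambda(v,r)$ realizes the field of rank one operators $v\otimes v/r$. We now write any uniformly positive field as a sum of such terms. The procedure is the classical rank one reduction of a positive matrix, except that only half of each term is removed. The remainder then stays invertible, so that at the next step the desired direction can be replaced by a nearby flow.

\begin{Le}\label{split}
Let $A$ be a measurable field of symmetric operators on $\ell^2$ such that $\delta I\leq A\leq I$ for a constant $\delta>0$. There are flows $v_k$ and functions $r_k\in L^1(\mu)$, with $r_k\geq|v_k|^2$, such that for every $\xi\in\cH$
$$A\xi\cdot\xi=\sum_k\frac{(\xi\cdot v_k)^2}{r_k}\quad\mbox{in }L^1(\mu),\qquad A\xi=\sum_k\frac{\xi\cdot v_k}{r_k}\,v_k\quad\mbox{in }\cH.$$
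\end{Le}

\begin{proof}
Let $(\xi_k)_{k\geq1}$ take each value of a countable dense subset of $\cH$ infinitely often. Put $A_1=A$. Suppose that $A_k$ is defined and satisfies $2^{1-k}\delta I\leq A_k\leq I$, and write $Q_k(\xi)=\int A_k\xi\cdot\xi\,d\mu$. Since $A_k^{-1}$ is bounded, Lemma \ref{dense} c) gives a flow $v_k$ such that
$$Q_k(\xi_k-\eta_k)\leq1/k,\qquad\mbox{where }\eta_k=A_k^{-1}v_k.$$
We set
$$r_k=2\,\eta_k\cdot v_k,\qquad A_{k+1}=A_k-\frac{v_k\otimes v_k}{r_k}.$$
Then $r_k$ is integrable and $r_k\geq2|v_k|^2$. At each point, and for every vector $\xi$,
$$A_{k+1}\xi\cdot\xi=\frac12A_k\xi\cdot\xi+\frac12\min_{t\in\R}A_k(\xi-t\eta_k)\cdot(\xi-t\eta_k).$$
So $A_k/2\leq A_{k+1}\leq A_k$, and the induction continues. Taking $t=1$ we also get
$$Q_{k+1}(\xi_k)\leq\frac12Q_k(\xi_k)+\frac1{2k}.$$

The forms $Q_k$ decrease to a bounded nonnegative quadratic form $Q$. The last inequality gives $Q\leq Q/2$ on a dense set, hence $Q=0$. The remainders of the two series are $A_k\xi\cdot\xi$ and $A_k\xi$. They tend to zero since $\|A_k\xi\|^2\leq Q_k(\xi)$.
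\end{proof}

\subsection{The local case}

\begin{Th}\label{main}
Let $(\cE,\cF)$ be a regular strongly local Dirichlet form on $L^2(m)$. There is a network $\Pi$, with $\sigma_\Pi\ll\mu$, which has the following properties.

a) Each polar set is avoided by almost every wire. Each $u\in\cF$ is absolutely continuous along almost every wire, and $\en u=\Gamma_\Pi[u]$. In particular
$$\cE(u)=\int\!\!\int_0^1\Big(\frac d{ds}u(w_s)\Big)^2ds\,\Pi(dw).$$

b) A Borel function $u\in L^2(m)$ satisfies $E_\Pi(u)<\infty$ if and only if it coincides $\mu$-a.e. with an element of $\cF$.

\noindent If the form has a carr\'e du champ, then $\cE=E_\Pi$ on the whole of $L^2(m)$, infinite values included.
\end{Th}

\begin{proof}
The network is made of three layers.

$1^o$. Lemma \ref{split} with $A=I/2$ gives pairs $(v_k,r_k)$. Let $\Lambda_k=\Lambda(v_k,r_k)$.

$2^o$. Let $(h_j)_{j\geq1}$ be a sequence in $L^1\cap L^2(\mu)$ which is dense in $L^2(\mu)$, and let $\zeta_j=\nabla Gh_j$. By Lemma \ref{split},
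$$\zeta_j=\sum_kc_{jk}v_k,\qquad\mbox{where}\quad c_{jk}=\frac{2\,\zeta_j\cdot v_k}{r_k},\qquad\sum_k\int c_{jk}^2r_k\,d\mu=2\|\zeta_j\|^2.$$
The space $\cC$ is dense in $L^2(r_k\mu)$, and $|v_k|^2\leq r_k$. So for each $j$ we can choose $\varphi_{jk}\in\cC$, equal to zero except for finitely many $k$, such that
$$\sum_k\int\varphi_{jk}^2r_k\,d\mu\leq4\|\zeta_j\|^2\qquad\mbox{and}\qquad\|v'_j\|\leq2^{-j}\|\zeta_j\|,$$
where $v'_j=\zeta_j-\sum_k\varphi_{jk}v_k$. By Lemma \ref{dense}, $v'_j$ is a flow. Put $r'_j=2^{j+2}|v'_j|^2$ and $\Lambda'_j=\Lambda(v'_j,r'_j)$. Note that
$$\int r'_j\,d\mu\leq2\|\zeta_j\|^2\qquad\mbox{and}\qquad B:=\sum_j\frac{v'_j\otimes v'_j}{r'_j}\leq\frac I4.$$

$3^o$. Lemma \ref{split} with $A=I/2-B$ gives a third sequence of pairs, and we denote their networks by $\Lambda''_k$.

Let $\Pi$ be the sum of all the $\Lambda_k$, $\Lambda'_j$ and $\Lambda''_k$, the constant wires being discarded. The three fields of operators add up to $I$, so a) follows from Proposition \ref{wires} a). The measure $\Pi$ is $\sigma$-finite, because $\sum_nD(\phi_n\circ w)$ is $\Pi$-integrable and is positive on non-constant wires.

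The ``if'' part of b) follows from a), since $\sigma_\Pi\ll\mu$. Conversely, let $u\in L^2(m)$ satisfy $E_\Pi(u)<\infty$. Assume first that $u$ is bounded, so that $u\in L^2(\mu)$. We have
$$h_j-Gh_j=\nabla^*\zeta_j=\sum_k\nabla^*(\varphi_{jk}v_k)+\nabla^*v'_j.$$
Proposition \ref{wires} b) then gives
\begin{align*}
\Big|\int u\,(h_j-Gh_j)\,d\mu\Big|&\leq\sum_kE_{\Lambda_k}(u)^{1/2}\Big(\int\varphi_{jk}^2r_k\,d\mu\Big)^{1/2}+E_{\Lambda'_j}(u)^{1/2}\Big(\int r'_j\,d\mu\Big)^{1/2}\\
&\leq4\,E_\Pi(u)^{1/2}\,\cE(Gh_j)^{1/2}.
\end{align*}
By density the resulting inequality holds with any $h\in L^2(\mu)$ in place of $h_j$. In other words,
$$\Big|\int u\,Lg\,d\mu\Big|\leq4\,E_\Pi(u)^{1/2}\cE(g)^{1/2}$$
for every $g$ in the domain of $L$. Take for $g$ the spectral projection $\1_{[0,n]}(-L)u$. The left-hand side is then $\cE(g)$, so $\cE(g)\leq16E_\Pi(u)$. Letting $n\to\infty$, we see that $u$ coincides $\mu$-a.e. with an element of $\cF^\mu$. By a), the energy of this element is $E_\Pi(u)$.

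For unbounded $u$, this applies to the truncations $u_n=(-n)\vee u\wedge n$, and $\cE(u_n)=E_\Pi(u_n)\leq E_\Pi(u)$. So the class of $u$ in $L^2(m)$ belongs to $\cF$. If $\tilde u$ is its quasi-continuous version, then $u_n=(-n)\vee\tilde u\wedge n$ $\mu$-a.e. for every $n$. Hence $u=\tilde u$ $\mu$-a.e.
\end{proof}

\begin{Rq}
Regularity only serves to give a meaning to the continuity of the wires. A Dirichlet form on a standard $\sigma$-finite measure space is isomorphic to a regular one (\cite{fot} Appendix A.4), and the results of this part apply to that model. The network is far from unique, as the Laplacian already shows.
\end{Rq}

Point b) allows us to rebuild the process from linear diffusions. Suppose for simplicity that $X$ is compact and that there is a carr\'e du champ. Add to $\Pi$ constant wires distributed according to $m$, so that $\sigma_\Pi$ is equivalent to $m$. We can then choose $\theta>0$ such that $M=\theta(w,s)\,\Pi(dw)\,ds$ has image $m$ under $(w,s)\mapsto w_s$. Let $T:L^2(m)\to L^2(M)$ be the isometry $Tu(w,s)=u(w_s)$.

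The form $\int D(U(w,\cdot))\,\Pi(dw)$ is closed on $L^2(M)$. Its semigroup $(q_t)$ keeps $w$ fixed and moves $s$ as the reflected diffusion on natural scale with speed measure $\theta(w,s)ds$. Theorem \ref{main} says that $(\cE,\cF)$ is the image of this one-dimensional structure, in the sense of \cite{bh} Chap. V \S1.

\begin{Cor}
Under these assumptions, the semigroup of $(\cE,\cF)$ is the strong limit $p_t=\lim_n(T^*q_{t/n}T)^n$.
\end{Cor}

\begin{proof}
Apply Kato's product formula \cite{kato}, which holds for any two nonnegative closed forms, densely defined or not, to the form of $(q_t)$ and to the zero form with domain $TL^2(m)$. By Theorem \ref{main} their sum is $\cE$, transported by $T$.
\end{proof}

The diffusion is thus the limit of the following scheme: choose at random a wire through the present position, diffuse along it for a short time, and start again.

\subsection{The case of forms with jumps}

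Let $(\cE,\cF)$ now be any regular Dirichlet form. We count killing as a jump to $\partial$. The Beurling-Deny formula (\cite{fot} \S3.2 and \S4.5) then reads
\begin{equation}\label{BD}
\cE(u)=\cE^c(u)+\int(u(x)-u(y))^2J(dx,dy),\qquad u\in\cF,
\end{equation}
where $\cE^c$ is the strongly local part and $J$ is a $\sigma$-finite measure on $X_\partial\times X_\partial$ off the diagonal. Neither the marginals of $J$ nor the energy measures $\mu^c_{\langle u\rangle}$ of $\cE^c$ charge polar subsets of $X$.

We join any two points by a segment. The probability measures
$$(1-s)\varepsilon_x+s\varepsilon_y,\qquad x,y\in X_\partial,\quad s\in[0,1],$$
form a compact metrizable space $\hat X_\partial$ for the weak topology. It contains $X_\partial$, and we put $\hat X=\hat X_\partial\setminus\{\varepsilon_\partial\}$. A Borel function $u$ on $X$ is extended by linear interpolation: $\hat u(p)=\int u\,dp$.

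\begin{Th}\label{jumps}
For every regular Dirichlet form there is a network $\Pi$ on $\hat X$ such that $\cE(u)=E_\Pi(\hat u)$ for all $u\in\cF$. Conversely, if a Borel function $u\in L^2(m)$ satisfies $E_\Pi(\hat u)<\infty$, then its class belongs to $\cF$.
\end{Th}

\begin{proof}
Let $\Pi_J$ be the network of the segments $s\mapsto(1-s)\varepsilon_x+s\varepsilon_y$ under $J$. Let $\hat m$ be the sum of $m$ and of a finite measure equivalent to $\sigma_{\Pi_J}$. We work on the support of $\hat m$ in $\hat X$.

Let $\hat\cC$ be the algebra of the functions $U=F(\hat u_1,\ldots,\hat u_n)$ with $u_i\in\cC$, $F$ of class $C^1$ and $F(0)=0$. By the Stone-Weierstrass theorem it is dense in $C_0$. For $U\in\hat\cC$ we have $U|_X\in\cC$, and we put
$$\hat\cE(U)=\cE^c(U|_X)+E_{\Pi_J}(U)<\infty.$$
By (\ref{BD}) and the Cauchy-Schwarz inequality on each segment,
\begin{equation}\label{trace}
\cE(U|_X)\leq\hat\cE(U),\qquad\mbox{and}\qquad\hat\cE(\hat u)=\cE(u)\ \mbox{ for }u\in\cC.
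\end{equation}

The form $\hat\cE$ is closable in $L^2(\hat m)$. Indeed, let $(U_n)$ be $\hat\cE$-Cauchy and tend to zero in $L^2(\hat m)$. By (\ref{trace}) and the closedness of $\cE$ we have $\cE^c(U_n|_X)\leq\cE(U_n|_X)\to0$. By Proposition \ref{easy} b) we have $E_{\Pi_J}(U_n)\to0$.

Moreover $\hat\cE(U)$ is the total mass of the measure $\mu^c_{\langle U|_X\rangle}+\Gamma_{\Pi_J}[U]$, which obeys the chain rule. So the closure $(\hat\cE,\hat\cF)$ is a regular strongly local Dirichlet form, with these energy measures on $\hat\cC$ (\cite{fot} \S3.1 and \S3.2). Let $\Pi$ be the network that Theorem \ref{main} attaches to it.

If $P\subset X$ is a Borel polar set, then $\{p:p(P)>0\}$ is negligible for $\hat m$ and for the energy measures of $\hat\cE$, hence for $\sigma_\Pi$. Given $u\in\cF$, take $u_n\in\cC$ converging to $u$ in $\cF$ and outside a polar set. Then $\hat u_n\to\hat u$ $\sigma_\Pi$-a.e., and Proposition \ref{easy} a) gives
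$$E_\Pi(\hat u-\hat u_n)\leq\liminf_k\cE(u_k-u_n)=\cE(u-u_n).$$
Hence $E_\Pi(\hat u)=\lim_n\cE(u_n)=\cE(u)$.

Conversely let $u\in L^2(m)$ satisfy $E_\Pi(\hat u)<\infty$. The truncations of $\hat u$ are in $L^2(\hat m)$. By Theorem \ref{main} they belong to $\hat\cF$, with energies at most $E_\Pi(\hat u)$. The inequality in (\ref{trace}) extends to $\hat\cF$ by closure. So the truncations of $u$ are in $\cF$ with bounded energies, and $u\in\cF$.
\end{proof}

\section{Closability and change of time}

\subsection{A necessary and sufficient condition on $\R^d$}

Let $X$ be an open subset of $\R^d$ and let $\nu=(\nu_{ij})$ be a Radon measure on $X$ with values in the nonnegative symmetric matrices. We consider
\begin{equation}\label{pre}
e(u)=\sum_{i,j}\int\partial_iu\,\partial_ju\,d\nu_{ij},\qquad u\in C_c^\infty(X).
\end{equation}
By a reference measure we mean a Radon measure on $X$ with full support.

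\begin{Th}\label{clos}
The following conditions are equivalent.

i) The form $e$ is closable in $L^2(m)$ for at least one reference measure $m$.

ii) There is a network $\Pi$, carried by curves $w:[0,1]\to X$ of class $H^1$, such that for all relatively compact Borel sets $B$
$$\nu_{ij}(B)=\int\!\!\int_0^1\1_B(w_s)\,\dot w_s^i\,\dot w_s^j\,ds\,\Pi(dw).$$

iii) The form $e$ is closable in $L^2(m)$ for every reference measure $m$ such that $\sum_i\nu_{ii}\ll m$.
\end{Th}

\begin{proof}
i)$\Rightarrow$ii). The closure of $e$ satisfies (L) (\cite{fot} \S3.1), and $\en u=\sum\partial_iu\,\partial_ju\,\nu_{ij}$ for $u\in C_c^\infty(X)$. Apply Theorem \ref{main} a) to countably many test functions which agree with the coordinates on an exhausting sequence of compact sets. Almost every wire is then of class $H^1$ on each compact interval during which it stays in $X$. The formula in ii) follows by polarization.

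It remains to remove $\partial$. Cut $\{s:w_s\in X\}$ into its maximal closed dyadic intervals $I$. Replace $w$ by the pieces $w|_I$, each one rescaled to $[0,1]$ and given the weight $1/|I|$, and discard the constant pieces. This leaves the integrals unchanged.

ii)$\Rightarrow$iii). We may assume that no wire is constant. We have $e=E_\Pi$ on $C_c^\infty(X)$. Let $(u_n)$ be $e$-Cauchy and tend to zero in $L^2(m)$, and let $g$ be the limit of $(u_n\circ w)'$ in $L^2(\Pi\otimes ds)$. We must show that $g=0$.

Along a subsequence, $u_n\to0$ outside a Borel set $B$ with $m(B)=0$, and $(u_n\circ w)'\to g(w,\cdot)$ in $L^2(0,1)$ for almost every $w$. The set $S_w=\{s:\dot w_s\neq0\}$ has positive measure. Since $\sum_i\nu_{ii}(B)=0$, for almost every $w$ we have $w_s\notin B$ for a.e. $s\in S_w$. Hence $u_n\circ w$ converges in $H^1$ to a function which vanishes a.e. on $S_w$. Its derivative $g(w,\cdot)$ therefore vanishes a.e. on $S_w$. Outside $S_w$ all the $(u_n\circ w)'$ vanish a.e. So $g=0$.

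iii)$\Rightarrow$i). Take $m=dx+\sum_i\nu_{ii}$.
\end{proof}

The theorem covers, in particular, all the forms $\int(\xi\nabla u\cdot\nabla u)\,dm$ on $L^2(m)$, where $\xi$ is a locally integrable nonnegative symmetric matrix, with no ellipticity assumption. If $m$ does not dominate $\nu$, condition ii) is still necessary. Which of these $m$ are admissible is a question of change of time, studied by Fukushima-Sato-Taniguchi \cite{fst}.

There is a similar statement with jumps.

\begin{Cor}
Let $e$ be a finite form on $C_c^\infty(X)$, obtained by adding to (\ref{pre}) a jump term as in (\ref{BD}). It is closable for at least one reference measure if and only if $e(u)=E_\Pi(\hat u)$ on $C_c^\infty(X)$ for some network $\Pi$ on $\hat X$.
\end{Cor}

\begin{proof}
If $e$ is closable, its closure is a regular Dirichlet form and Theorem \ref{jumps} applies.

Conversely, let $\sigma_0$ be a finite measure equivalent to $\sigma_\Pi$, and let $m=dx+\int p|_X\,\sigma_0(dp)$. If $u_n\to0$ $m$-a.e., then $\hat u_n\to0$ $\sigma_\Pi$-a.e. Proposition \ref{easy} a) gives $e(u_n)\leq\liminf_ke(u_n-u_k)$, which implies closability.
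\end{proof}

\subsection{A metric after a change of time}

The next result is independent of Part 3. It shows that the metric theory recalled in the introduction also reaches every form satisfying (L), provided that the speed measure may be changed. For a function $f$ on a metric space, let $\lip f(x)$ be the infimum of the Lipschitz constants of $f$ on the neighbourhoods of $x$.

\begin{Th}\label{metric}
Under (L), there are a finite measure $\kappa$ equivalent to $\mu$ and a metric $d$ defining the topology of $X_\partial$ such that:

a) every Lipschitz function $f$ with compact support in $X$ belongs to $\cF$, and $\en f\leq(\lip f)^2\kappa$;

b) the functions in a) for which equality holds are dense in $\cC$ for the norm $\cE^{1/2}+\|\cdot\|_\infty$.

\noindent Hence the form of the process time changed by $\kappa$ is the Cheeger energy of $(X,d,\kappa)$, that is, the lower semicontinuous envelope in $L^2(\kappa)$ of $\int(\lip f)^2d\kappa$, defined on compactly supported Lipschitz functions.
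\end{Th}

Ambrosio-Gigli-Savar\'e \cite{ags2} showed that the equality of a Dirichlet form with a Cheeger energy is a matter of upper semicontinuity of the carr\'e du champ. It is also known that a change of measure makes the carr\'e du champ of countably many functions bounded (cf. Hinz-Kelleher-Teplyaev \cite{hkt}). The point is that a second change makes it upper semicontinuous.

\begin{proof}
$1^o$. {\it The measure.} Fix a countable base of relatively compact open sets of $X$. Let $(f_n)$ be dense in $\cC$ for the norm of b). We require that, for all basic sets with $\overline{V'}\subset V$, it contains a function $\psi\geq0$ supported in $V$ and equal to $1$ on $V'$. Let $\kappa_0$ be the sum of a finite measure equivalent to $m$ and of a convergent series $\sum c_n\en{f_n}$ with $c_n>0$. Then $\kappa_0$ is equivalent to $\mu$, and $\en{f_n}=\gamma_n\kappa_0$ with $\gamma_n$ bounded.

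By Lusin's theorem there are compact sets $K_j$, whose union carries $\kappa_0$, on each of which all the $\gamma_n$ are continuous. Choose $\beta_j\geq0$ which vanishes on $K_j$, is continuous outside $K_j$, tends to $+\infty$ when $K_j$ is approached from outside, and satisfies $\int\beta_j\,d\kappa_0\leq2^{-j}$. This is possible since, for any auxiliary metric, $\kappa_0(0<\mbox{dist}(\cdot,K_j)<t)\to0$ as $t\to0$.

The function $\beta=1+\sum_j\beta_j$ is lower semicontinuous. Put
$$\kappa=\beta\kappa_0,\qquad g_n=(\gamma_n/\beta)^{1/2},\qquad\mbox{so that}\quad\en{f_n}=g_n^2\,\kappa.$$
Each $g_n$ is bounded. It is upper semicontinuous at every point $x$ of $K_j$, because its restriction to $K_j$ is, and because $g_n(y)\to0$ as $y\to x$ outside $K_j$.

$2^o$. {\it The metric.} Let $\cK$ be the set of continuous functions $f$ on $X$ which are locally in $\cF$ and satisfy $\en f\leq\kappa$. By the chain rule and the lower semicontinuity of energy measures, $\cK$ is stable under maximum, minimum, change of sign, addition of constants and uniform limits. It contains a positive multiple of each $f_n$.

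Let $(h_k)$ enumerate these multiples together with the functions
$$h=(-\delta\psi)\vee(f_n/c-t)\wedge\delta\psi.$$
Here $c>0$ and $t$ are rational, $\overline{V'}\subset V$ are basic sets such that $g_n\leq c$ on $V$, $\psi$ is the function attached to $(V',V)$, and $\delta\psi$ is its chosen multiple in $\cK$. Such an $h$ is supported in $V$, so it belongs to $\cK$ by locality. We put
$$d(x,y)=\sup_k\min\big(|h_k(x)-h_k(y)|,2^{-k}\big).$$
This is a continuous metric on the compact space $X_\partial$, so it defines its topology.

$3^o$. By the stability properties of $\cK$, each $d(\cdot,y)$ is in $\cK$. So is every $1$-Lipschitz function $f$, since it is a uniform limit of finite minima of functions $f(y)+d(\cdot,y)$. If $f$ is $c$-Lipschitz on an open set $V$, it agrees there with a globally $c$-Lipschitz function, so $\en f\leq c^2\kappa$ on $V$. This proves a).

Let $x\in\bigcup_jK_j$ and let $c>g_n(x)$ be rational. Then $g_n\leq c$ near $x$. Choosing $t$ close to $f_n(x)/c$, we find an $h_k$ equal to $f_n/c-t$ near $x$. Hence $\lip f_n(x)\leq c$, and so $\lip f_n\leq g_n$ $\kappa$-a.e. The function $f_n$ is Lipschitz, because it is bounded and is a multiple of some $h_k$. This proves b).

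Finally, $\kappa$ charges no polar set and dominates $m$. So the form of the time changed process is the closure of $(\cE,\cC)$ in $L^2(\kappa)$ (\cite{fot} \S6.2). It is at most the Cheeger energy by a), and at least the Cheeger energy by b).
\end{proof}

\section{The domain of the lent particle formula}

Assume that $(\cE,\cF)$ satisfies (L) and has a carr\'e du champ, and let $\Pi$ be the network of Theorem \ref{main}. Let $N$ be a Poisson measure on $X$ with intensity $m$ and law $\bbP$. For $F=\E F+\sum_{n\geq1}I_n(f_n)$ in $L^2(\bbP)$, with symmetric kernels $f_n$, put
$$\mathbf E(F)=\sum_{n\geq1}n\,n!\int\cE(f_n(\cdot,z))\,m^{\otimes(n-1)}(dz),\qquad\mathbb D=\{F:\mathbf E(F)<\infty\}.$$
This is the Dirichlet form of the second quantization of the semigroup of $\cE$ (Surgailis \cite{surgailis}), that is, the upper structure of \cite{bd} (see \S3.2.5 there).

The lent particle formula of \cite{bd} computes the carr\'e du champ of a functional already known to be in $\mathbb D$. If the lent particle is moved along a wire, the same computation also decides whether the functional is in $\mathbb D$. In what follows $N+\varepsilon_\partial$ means $N$.

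\begin{Pro}
For every $F\in L^2(\bbP)$, infinite values included,
$$\mathbf E(F)=\E\int D\big(s\mapsto F(N+\varepsilon_{w_s})\big)\,\Pi(dw).$$
\end{Pro}

\begin{proof}
By Mecke's formula and $\sigma_\Pi\ll m$, the right-hand side depends only on the class of $F$. Both sides are lower semicontinuous and decrease under truncation, so we may assume that $F$ is bounded.

We use twice the following form of Parseval's identity. Let $q$ be a closed nonnegative form on a separable Hilbert space, $Z$ a square integrable function with values in that space, and $(G_i)$ an orthonormal basis of the scalar $L^2$ space. Then $\int q(Z)=\sum_iq(\int G_iZ)$. This is clear for bounded $q$, and follows in general by monotone approximation.

Put $\Delta_xF=F(N+\varepsilon_x)-F(N)$. Take an orthonormal basis $(G_i)$ of $L^2(\bbP)$ made of multiple integrals, and let $u_i(x)=\E[G_i\Delta_xF]$. The kernel of order $n-1$ of $\Delta_xF$ is $nf_n(x,\cdot)$ (Last-Penrose \cite{lp}). So if $G_i=I_{n-1}(g)$, where $(n-1)!\,\|g\|^2=1$, we have
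$$u_i(x)=n!\int f_n(x,z)\,g(z)\,m^{\otimes(n-1)}(dz),$$
and $u_i\in L^2(m)$. Parseval's identity for $\cE$ gives $\mathbf E(F)=\sum_i\cE(u_i)$. Parseval's identity for $D$ shows that the right-hand side of the statement is $\sum_iE_\Pi(u_i)$. The two sums agree term by term by Theorem \ref{main}.
\end{proof}

In particular, $F\in L^2(\bbP)$ belongs to $\mathbb D$ as soon as $x\mapsto\Delta_xF$ is almost surely in $\cF$ with integrable energy. The core hypothesis (BC) of \cite{bd} is not needed.

\section{Examples}

\subsection{Hamza's condition}

Let $d=1$ in Theorem \ref{clos}. By the area formula, a curve $w$ contributes the measure $a_w\,dx$, where $a_w(x)=\sum_{s:w_s=x}|\dot w_s|$. This measure is carried by the range $R_w$ of $w$, which is an interval, and $\int_{R_w}a_w^{-1}dx\leq1$. So condition ii) gives $\nu=a\,dx$ with $a=\int a_w\,\Pi(dw)$.

Consider the open intervals $I$ with rational ends which are contained in $R_w$ for all $w$ in some set $S$ with $0<\Pi(S)<\infty$. Jensen's inequality gives $\int_Ia^{-1}dx\leq1/\Pi(S)$, and $a$ vanishes a.e. outside the union of these intervals. This is Hamza's condition. Conversely, a compact interval on which $a$ and $1/a$ are integrable is a single wire, parametrized proportionally to the scale $\int dx/a$.

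The same use of the area formula makes the scalar energy image density explicit for every form satisfying (L). For $u\in\cF$, the image of $\en u$ under $u$ has the density
$$t\longmapsto\int\sum_{s:\,u(w_s)=t}|(u\circ w)'(s)|\;\Pi(dw).$$

\subsection{A wire with infinitely many jumps}

Let $K\subset[0,1]$ be a nowhere dense compact set of positive measure containing $0$ and $1$, with gaps $(a_n,b_n)$. By the previous example, $\int_Ku'^2dx$ is not closable for any reference measure. On the other hand
$$\int_Ku'^2dx+\sum_n\frac{(u(b_n)-u(a_n))^2}{b_n-a_n}$$
is the energy of one wire of $\hat X$, which follows $K$ and crosses each gap along a segment. Thus Theorem \ref{jumps} cannot be obtained by representing the two terms of the Beurling-Deny formula separately.

\subsection{The Sierpi\'nski carpet}

For Brownian motion on the Sierpi\'nski carpet, the energy measures are singular with respect to the Hausdorff measure $m$ (Hino \cite{hino}), and the intrinsic metric relative to $m$ vanishes identically. Theorem \ref{main} applies all the same. There is a measure on curves in the carpet such that each function of finite energy is absolutely continuous along almost every curve, and its energy is the integral of its energies along these curves. All this energy is spent in an $m$-negligible set. By Theorem \ref{metric}, the same form is also a Cheeger energy, for a metric which defines the usual topology of the carpet and a suitable finite measure.

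\end{document}
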